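# Global smooth Prandtl boundary layers with rough and degenerate data, blowing, and a general outer flow

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We consider the Prandtl system for $t>0$, $0<x<L$, $y>0$:
$$
\begin{gathered}
u_t+uu_x+vu_y+P_x=u_{yy},\qquad u_x+v_y=0,\\
(u,v)|_{y=0}=(0,v_0),\quad u|_{y=\infty}=U,\quad u|_{t=0}=u_0,\quad u|_{x=0}=u_1 .
\end{gathered}\tag{1.1}
$$
Here $U>0$ and $v_0$ are smooth on $[0,\infty)\times[0,L]$, and $F:=-P_x=U_t+UU_x$.

### Previous results

Oleinik solved (1.1) for strictly monotone data when the time or the length is small [OS]. Xin and Zhang [XZ] constructed global weak solutions when $P_x\le0$ and $v_0\le0$. Xin, Zhang and Zhao [XZZ] proved uniqueness and $L^1$ stability in a BV class with $u_y\asymp U-u$. They also established interior regularity in Crocco variables.

The strongest global result I know is that of Jia, Lei and Yuan [JLY]. For $U\equiv1$ and $v_0=0$, they prove smoothness up to the wall. They obtain global weak and classical solutions for strictly monotone data with algebraic, exponential or Gaussian matching to the outer flow. They state the extension to a general favorable pressure as an expectation.

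Three other results are relevant.

- Zhu and Wang [ZW] prove local well-posedness for $x$-periodic Sobolev data with a degenerate critical point of cubic type.
- Wang and Zhu [WZ] show that an adverse pressure can produce back flow.
- Guo, Wang and Zhang [GWZ] prove asymptotic stability of Blasius-like states for $U\equiv1$, with a rate, under conditions on derivatives of the data.

### What is new

We prove global existence, uniqueness and smoothness up to the wall for **every favorable outer flow and every $v_0$**, including blowing. The data need no derivatives, no compatibility conditions and no matching rate. They may have jumps, and their shear may vanish away from the wall.

For **an arbitrary pressure**, we show that a strictly monotone solution can break down only through vanishing of the wall shear. Sufficient suction prevents this for all time. We also obtain an explicit contraction inequality, and large-data convergence to steady or periodic states.

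### Formulation

Put $\eta=u/U$, $w=u_y/U$, $\rho=1/w$, and
$$A=(1-\eta^2)U_x+(1-\eta)U_t/U,\qquad B=\eta U_x+U_t/U .$$
The Crocco form of (1.1) is
$$\rho_t+(\eta U\rho)_x+(A\rho+w_\eta)_\eta=0,\qquad (A\rho+w_\eta)|_{\eta=0}=v_0. \tag{1.2}$$
The velocity is recovered from $y=\int_0^{u/U}\rho\,d\eta$. The data are measurable functions $\rho_0(x,\eta)\ge0$ and $\rho_1(t,\eta)\ge0$, related to $u_0,u_1$ in the same way. An interval on which $\rho_i=0$ is a jump of $u_i$.

The data are **nondegenerate** if they are bounded on $\{\eta\le\theta,\ t\le T\}$ for all $\theta<1$ and $T<\infty$. More generally, they are **admissible** if, for each $T$, the following hold uniformly in $x$ and $t\le T$:

- **(a)** The $\rho_i$ are bounded on $\{\eta\le\eta_*\}$ for some $\eta_*\in(0,1)$.
- **(b)** For each $\theta<1$ there are $M$ and $\gamma\in(0,1]$ such that $\int_I\rho_i\,d\eta\le M|I|^\gamma$ for all intervals $I\subset[0,\theta]$.

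For example, smooth nondecreasing profiles are admissible if the wall shear is positive and $\partial_yu_i$ vanishes only to finite order in $y$. No rate is imposed as $\eta\to1$.

Let $\Omega=(0,T)\times(0,L)\times[0,1)$, which includes the wall, and let $\Omega^\theta=\Omega\cap\{\eta<\theta\}$.

**Definition.** A *local solution* is a function $\rho>0$ with $\rho,w\in L^\infty_{\rm loc}(\Omega)$ and $\rho_\eta\in L^2_{\rm loc}(\Omega)$ such that
$$\int\big[\rho(\varphi_t+\eta U\varphi_x)+(A\rho+w_\eta)\varphi_\eta\big]+\int_{\eta=0}v_0\varphi=0\qquad(\varphi\in C^1_c(\Omega)).$$
It *takes the data* if, for every $\theta<1$, we have $\rho\in L^1(\Omega^\theta)$ and
$$\frac1h\int_{\Omega^\theta\cap\{t<h\}}|\rho-\rho_0|+\frac1h\int_{\Omega^\theta\cap\{x<h\}}\eta|\rho-\rho_1|\to0\qquad(h\to0).$$
It is a *solution* if, in addition,
$$\delta^{-1}\int_{\Omega\cap\{\eta>1-\delta\}}w\to0\qquad(\delta\to0).\tag{1.3}$$
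A solution is *regular* if $\rho$ is bounded on every $\Omega^\theta$.

The weak solutions of [XZZ] are solutions in this sense. Write $d=\min(1,t,x)$ and $\Phi(s)=s\sqrt{2-\log s}$.

**Theorem 1 (favorable pressure).** Let $P_x\le0$, let $v_0$ be arbitrary, and let the data be admissible. For every $T$ there is a unique solution. It defines a solution $(u,v)$ of (1.1) that is $C^\infty$ for $t>0$, $0<x<L$, $y\ge0$, with $u_y>0$. Moreover, $w\ge c>0$ on some $\Omega^{\theta_0}$ with $\theta_0>0$. For each $\theta<1$ there are $c,N>0$ such that $w\ge c\,d^N$ on $\Omega^\theta$.

**Theorem 2 (regularity and contraction).** Let $U$ and $v_0$ be arbitrary.

(i) Every solution is $C^\infty$ in $\Omega$ and defines a smooth $(u,v)$ satisfying the equations in (1.1) and the conditions at $y=0,\infty$. With $C$ independent of $\rho_0,\rho_1$,
$$w\le C\,d^{-1/2}\,\Phi(1-\eta).\tag{1.4}$$

(ii) Let $\rho,\tilde\rho$ be solutions with the same $U$. Put $\lambda_0=\sup_{t\le T,\,x}(-U_x)_+$ and $\sigma=e^{-\lambda_0t}U(1-\eta)$. For $t_1<T$ and $x_1<L$, with all integrals restricted to $t\le t_1$, $x\le x_1$,
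$$
\begin{aligned}
&\int_{t=t_1}\sigma(\rho-\tilde\rho)_++\int_{x=x_1}\eta U\sigma(\rho-\tilde\rho)_++\int_{\eta=0}\sigma(\tilde w-w)_+\\
&\quad\le\int_{t=0}\sigma(\rho_0-\tilde\rho_0)_++\int_{x=0}\eta U\sigma(\rho_1-\tilde\rho_1)_++\int_{\eta=0}\sigma(v_0-\tilde v_0)_+ .
\end{aligned}\tag{1.5}
$$
In particular, solutions are unique.

Since $\int|u-\tilde u|\,dy\le\int U(1-\eta)|\rho-\tilde\rho|\,d\eta$, inequality (1.5) controls both the velocity and the wall shear in $L^1$.

**Theorem 3 (arbitrary pressure).** Let $U,v_0$ be arbitrary and the data nondegenerate.

(i) There is a maximal $T_*\in(0,\infty]$ such that a regular solution exists for all $T<T_*$. If $T_*<\infty$, then
$$\liminf_{t\uparrow T_*}\ \inf_{0<x<L}u_y(t,x,0)=0 .$$

(ii) Suppose that $U$, $1/U$, $U_x$ and each restriction $\rho_1|_{\eta\le\theta}$, $\theta<1$, are bounded uniformly in $t\ge0$. There is $\kappa>0$, independent of $v_0$, such that
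$$v_0\le0\quad\text{and}\quad P_x\le\kappa|v_0|$$
imply $T_*=\infty$ and $u_y(t,x,0)\ge\kappa$.

**Corollary 4 (long-time behavior).** Let $U,v_0,\rho_1$ be $T_0$-periodic in $t$, with $U_x\ge0$, $P_x\le0$ and $v_0\le0$. Assume that the data are nondegenerate and that $(1-\eta)\rho_i\in L^1$ (over one period when $i=1$). Then $\rho(\cdot+nT_0)$ converges in $C^\infty_{\rm loc}$, up to the wall, to a periodic solution independent of $\rho_0$. If $U,v_0,\rho_1$ are steady, so is the limit.

We claim no regularity at $t=0$ or $x=0$, where the data are only measurable, and no rate in Corollary 4.

**Notation.** Set
$$Df=f_t+(\eta Uf)_x,\qquad \mathcal T=\partial_t+\eta U\partial_x+A\partial_\eta,\qquad \mathcal Pw=\mathcal Tw+Bw-w^2w_{\eta\eta}.$$
On a given time interval, let $K$ bound $|A_\eta|$ and $|B|$. Direct computation gives
$$|A|\le K(1-\eta),\quad A|_{\eta=0}=F/U,\quad (\eta U)_x+A_\eta=-B,\quad \mathcal T[U(1-\eta)]=-U_xU(1-\eta).$$
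The left side of the equation in (1.2) equals $-w^{-2}\mathcal Pw$. We call $(A/w+w_\eta)|_{\eta=0}$ the *wall flux* of $w$.

## 2. Comparison and stability

We use the following chain rule. Suppose that, locally, $z,z_\eta\in L^2$ and $Dz\in L^2_{t,x}(H^1_\eta)^*$. Mollify in $(t,x)$. By Friedrichs' lemma, the commutator with $D$ tends to zero in $L^2_{\rm loc}$. We may therefore test with $\beta'(z)\varphi$, for $\beta\in C^2$ with $\beta''$ bounded, and use
$$\beta'(z)Dz=D\beta(z)+\eta U_x\big(z\beta'(z)-\beta(z)\big).$$

For the existence proof we also allow $w=W(\rho)$ in (1.2), where $W\in C^2(\mathbb R)$, $W'\le-c<0$, and $W',W''$ are bounded. Local solutions have this form on compact sets.

**Lemma 5.** Let $\rho,\tilde\rho$ satisfy (1.2) weakly, with right sides $g\le\tilde g$ and wall fluxes $v_0,\tilde v_0$, and let them take their data. Put $z=\rho-\tilde\rho$ and $\Gamma=(\tilde w-w)_+$. Let $\varphi\ge0$ be Lipschitz, $C^2$ in $\eta$, and zero near $\eta=1$. For almost every $(t_1,x_1)$, integrating over $t\le t_1$, $x\le x_1$,
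$$
\begin{aligned}
\int_{t=t_1}z_+\varphi+\int_{x=x_1}\eta Uz_+\varphi\le{}&\int_{t=0}z_+\varphi+\int_{x=0}\eta Uz_+\varphi+\int(z_+\mathcal T\varphi+\Gamma\varphi_{\eta\eta})\\
&+\int_{\eta=0}\big(\Gamma\varphi_\eta+(v_0-\tilde v_0)_+1_{z>0}\,\varphi\big),
\end{aligned}\tag{2.1}
$$
provided the terms containing $\Gamma$ have integrable positive parts. If both functions are in $L^2H^1_\eta$ up to $\eta=1$ and $z\le0$ there, then $\varphi=1$ is allowed.

*Proof.* First let $\varphi$ have compact support in $\Omega$. Choose $\beta$ with $\beta=0$ on $(-\infty,0]$, $\beta'=1$ on $[\delta,\infty)$, and $0\le\beta''\le2/\delta$. Test the difference of the equations with $\beta'(z)\varphi$. The term containing $\beta''$ is $\varphi$ times
$$\beta''(z)z_\eta\big[W'(\rho)z_\eta+Az+(W'(\rho)-W'(\tilde\rho))\tilde\rho_\eta\big]\le C\beta''(z)z^2(1+\tilde\rho_\eta^2)\le C\delta(1+\tilde\rho_\eta^2).$$
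Letting $\delta\to0$ gives the Kato inequality
$$0\le\int(z_+\mathcal T\varphi-\Gamma_\eta\varphi_\eta)+\int_{\eta=0}(v_0-\tilde v_0)_+1_{z>0}\,\varphi .$$
Integrate by parts in $\eta$. For general $\varphi$, apply the result to $\varphi\min(t/h,1)\min(x/h,1)$ times decreasing cutoffs at $t_1$ and $x_1$, and pass to the limit. The last assertion holds because $\beta'(z)$ then vanishes at $\eta=1$. ∎

**Proof of Theorem 2(ii).** Let $j$ be smooth and convex, with $j=0$ on $(-\infty,1]$ and $j'=1$ on $[2,\infty)$. Put $\varphi_\delta=\delta j(\sigma/\delta)$. Then $\varphi_\delta\uparrow\sigma$ as $\delta\downarrow0$, and $\mathcal T\varphi_\delta\le0$. For small $\delta$ we have $\partial_\eta\varphi_\delta=-\sigma$ on the wall. Finally,
$$\int\Gamma\,\partial_\eta^2\varphi_\delta\le\frac C\delta\int_{\delta<\sigma<2\delta}\tilde w .\tag{2.2}$$
This tends to zero by (1.3), so (2.1) yields (1.5) almost everywhere. Continuity (Proposition 10) and Fatou's lemma extend it to all $(t_1,x_1)$. ∎

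The same proof allows barriers. We may replace $\rho$ by $1/w^+$ if $\mathcal Pw^+\ge0$. We may replace $\tilde\rho$ by $1/w^-$ if $\mathcal Pw^-\le0$ and $w^-$ satisfies (1.3). The wall fluxes need only be compared where $z>0$.

**Lemma 6 (closure).** Let $\rho^n$ be local solutions that take data converging to $\rho_0,\rho_1$ in $L^1(\{\eta<\theta\})$ for every $\theta<1$. Assume that the $\rho^n$ are locally uniformly bounded in $\Omega$ and that
$$w^n\le Cd^{-1/2}\Phi(1-\eta+\varepsilon_n),\qquad\varepsilon_n\to0.$$
Then $\rho^n$ converges to a solution with data $\rho_0,\rho_1$.

*Proof.* Fix $\delta_0$ and use (2.1) and (2.2) with $\delta<\delta_0$. Since $d^{-1/2}$ is integrable,
$$\limsup_{m,n\to\infty}\Big(\operatorname*{ess\,sup}_t\int|\rho^m-\rho^n|\varphi_{\delta_0}\,dx\,d\eta+\operatorname*{ess\,sup}_x\int\eta|\rho^m-\rho^n|\varphi_{\delta_0}\,dt\,d\eta\Big)\le C\Phi(C\delta).$$
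Let $\delta\to0$. The sequence is Cauchy in these norms, so its limit takes the data. Testing with $\chi^2\rho^n$, for a cutoff $\chi$, bounds $\rho^n_\eta$ in $L^2_{\rm loc}(\Omega)$. Hence the weak equation passes to the limit. The bound on $w^n$ gives (1.3). ∎

## 3. A hypoelliptic estimate

Even reflection across the wall produces the transport speed $|\xi|$. The next lemma is a version of Bouchut's estimate [B] for this speed.

Let $\mathbb S=\mathbb R/2l\mathbb Z$, with $l$ large and fixed, and let $b(\xi)=|\xi|$ for $|\xi|\le l$. Put $\mathcal K=\partial_t+b\,\partial_x$.

**Lemma 7.** For $(\tau,k)\in\mathbb R^2$, put $\lambda=1+|\tau|+|k|$ and $\mathcal L=1+i(\tau+kb)-a_0\partial_\xi^2$, where $a_0>0$. If $f,g_0,g_1,g_2\in L^2(\mathbb S)$ and $\mathcal Lf=g_0+g_1'+g_2''$, then
$$\|f\|_2\le C_0\big(\lambda^{-2/3}\|g_0\|_2+\lambda^{-1/3}\|g_1\|_2+\|g_2\|_2\big).\tag{3.1}$$
The constant is locally uniform in $a_0$.

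*Proof.* By Lax–Milgram, $\mathcal L:H^2\to L^2$ is invertible. Its adjoint has the same form. By duality it suffices to prove
$$\lambda^{2/3}\|\phi\|_2+\lambda^{1/3}\|\phi'\|_2+\|\phi''\|_2\lesssim E:=\|\mathcal L\phi\|_2 .$$
Write $V=\tau+kb$ and $m=\|\phi\|_2$. The real part of $\langle\mathcal L\phi,\phi\rangle$ gives $\|\phi\|_{H^1}^2\lesssim Em$. The imaginary part of $\langle\mathcal L\phi,V\phi\rangle$ gives
$$\|V\phi\|_2^2\le E\|V\phi\|_2+a_0|k|\,\|\phi'\|_2\,m,\qquad\text{so}\qquad \|V\phi\|_2\lesssim E+\lambda^{1/2}m^{3/4}E^{1/4}.$$
This settles $\lambda\le2$.

For $\lambda\ge2$, the set $\{|V|\le\delta\lambda\}$ has measure $O(\delta)$, because either $|k|\gtrsim\lambda$ or $|V|\ge\lambda/4$ everywhere. Take $\delta=\lambda^{-1/3}$ and use $\|\phi\|_\infty^2\lesssim m\|\phi\|_{H^1}$. With $X=\lambda^{-2/3}E$ we get
$$m\lesssim\lambda^{-1/3}\|\phi\|_{H^1}+\lambda^{-2/3}\|V\phi\|_2\lesssim(mX)^{1/2}+X+m^{3/4}X^{1/4}.$$
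Thus $m\lesssim X$. The bounds for $\phi'$ and $V\phi$ follow, and the equation then bounds $\phi''$. ∎

Take the Fourier transform in $(t,x)$. For $g_0,g_1\in L^2(\mathbb R^2\times\mathbb S)$, the equation $(1+\mathcal K-\partial_\xi^2)f=g_0+\partial_\xi g_1$ then has a unique $L^2$ solution. Lemma 7, the energy estimate and Sobolev embedding give
$$\|f_\xi\|_2+\|f\|_{H^{1/3}}+\|f\|_{18/7}\le C(\|g_0\|_2+\|g_1\|_2).\tag{3.2}$$

Let $Q_r=(-r^2,0)\times(-r^3,r^3)\times(-r,r)$ and $Q_r^+=Q_r\cap\{\xi\ge0\}$. The next lemma is the kinetic Moser iteration of [PP, GIMV, Z]. We include the proof for the form we need.

**Lemma 8.** Let $\Lambda^{-1}\le a\le\Lambda$ be measurable, and let $b=\xi$ or $b=|\xi|$. Suppose that $f\ge0$ is bounded, $f_\xi\in L^2_{\rm loc}$, and
$$f_t+bf_x\le(af_\xi)_\xi+\Lambda|f_\xi|\quad\text{in }\mathcal D'(Q_r).$$
Then $\sup_{Q_{r/2}}f\le C(\Lambda,r)\|f\|_{L^2(Q_r)}$.

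*Proof.* If $b=\xi$, a Galilean shift makes $\xi>0$ on the cylinder. So (3.2) is available in both cases.

Every power $f^p$, $p\ge1$, satisfies the same inequality. For $r/2\le r_1<r_2\le r$, take a cutoff $\chi$ between $Q_{r_1}$ and $Q_{r_2}$. Testing with $\chi^2f^p$ gives
$$\|\chi(f^p)_\xi\|_2\le C(r_2-r_1)^{-1}\|f^p\|_{L^2(Q_{r_2})}.$$
Hence $g=1_{t<0}\chi^2f^p$ satisfies $(1+\mathcal K-\partial_\xi^2)g\le g_0+\partial_\xi g_1$, with $\|g_i\|_2\le C(r_2-r_1)^{-2}\|f^p\|_{L^2(Q_{r_2})}$.

Let $\tilde g$ solve the corresponding equation. Testing with $(g-\tilde g)_+$ gives $g\le\tilde g$. By (3.2),
$$\|f^p\|_{L^{18/7}(Q_{r_1})}\le C(r_2-r_1)^{-2}\|f^p\|_{L^2(Q_{r_2})}.$$
Iterate with $p=(9/7)^n$. ∎

## 4. Smoothness up to the wall

In the variables $\xi=\eta U$ and $q=\rho/U=1/u_y$, we have $\mathcal T=\partial_t+\xi\partial_x+F\partial_\xi$, and (1.2) becomes
$$q_t+\xi q_x=(q^{-2}q_\xi-Fq)_\xi,\qquad (q^{-2}q_\xi-Fq)|_{\xi=0}=-v_0 .\tag{4.1}$$
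If $\ell=\sqrt\tau/R$, then
$$R^{-1}q(t_0+\tau t,\ x_0+\tau\ell x,\ \ell\xi)\tag{4.2}$$
solves (4.1) with force $\tau F/\ell$ and wall datum $\sqrt\tau\,v_0$. Away from the wall, passing to the moving frame $(x-X(t),\xi-X'(t))$ replaces $F$ by $F-X''$.

**Lemma 9.** Let $q$ solve (4.1) in $Q_r^+$, or the interior equation in $Q_r$, with $|F|\le\Lambda$. Fix a sign and a level $k$, and put $e=(\pm(q-k))_+$. Assume $\Lambda^{-1}\le q\le\Lambda$ where $e>0$. In the wall case, assume also that $\pm q^2(Fq-v_0)\ge-\mu$ at wall points where $e>0$, with $0\le\mu\le1$. In the interior case put $\mu=0$. Then, on the cylinder of half the radius,
$$e\le C(\Lambda,r)\big(\|e\|_2+\mu\big).$$
The cylinder may cross the original boundaries $t=0$, $x=0$ and $x=L$, with $e$ extended by zero, provided $e$ takes zero data on the first two.

*Proof.* Put
$$f=\big(\pm(q-k)+\mu(\xi-r)-C_1\mu(t+r^2)\big)_+,$$
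so that $f\le e\le f+C\mu$. Where $f>0$, set $a=q^{-2}$. There $\pm aq_\xi=af_\xi-\mu a$.

In the weak formulation, integrate the terms $\mu a$ and $Fq$ by parts. The wall term has coefficient $-[\pm(Fq-v_0)+\mu a]\le0$. The interior errors are at most
$$|\mu a_\xi|+|Fq_\xi|\le C|f_\xi|+C\mu.$$
For large $C_1$, therefore, $f$ is a subsolution as in Lemma 8, also for test functions that do not vanish on the wall. In the wall case its even extension is a subsolution with $b=|\xi|$. Apply Lemma 8.

For the last assertion, use the cutoffs in $t$ and $x$ from Lemma 5. Their contributions at $t=0$ and $x=0$ tend to zero. The contribution at $x=L$ has the favorable sign, since the original velocity is nonnegative. The same cutoffs in the energy inequality show that $f_\xi$ is locally square integrable across these boundaries. ∎

**Proposition 10.** Every local solution is $C^\infty$ in $\Omega$. Its derivatives are locally bounded in terms of $U$, $v_0$ and local bounds for $\rho$ and $1/\rho$.

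*Proof.* **Step 1: Hölder continuity.** We use the interior theorems of [GIMV]. Let $f$ be a bounded weak solution, with $f_\xi\in L^2$, of
$$f_t+\xi f_x=(af_\xi)_\xi+a_1f_\xi\quad\text{in }Q_1,\qquad \Lambda^{-1}\le a\le\Lambda,\quad|a_1|\le\Lambda.$$
Then $\|f\|_{C^\alpha(Q_{1/2})}\le C\|f\|_{L^2(Q_1)}$. If $f\ge0$, also
$$\sup_{Q_s-(\Delta,0,0)}f\le C\inf_{Q_s}f.$$
The positive constants $\alpha,s,\Delta,C$ depend only on $\Lambda$.

Rescale about a wall point with $R=1$, $\tau=r^2$, $\ell=r$. The new force and wall datum are $O(r)$. Let $\omega$ be the oscillation of $q$ on $Q_4^+$. One of $q-\inf q$ and $\sup q-q$, call it $f$, is at least $\omega/2$ at $(-10,-10,1)$.

Fix $\delta\in(0,1/2)$. Every point of $Q_1\cap\{\xi\ge\delta\}$ is reached from $(-10,-10,1)$ by a curve $(t,X,X')$ with $\delta\le X'\le2$ and $|X''|\le1$. Indeed, take $X'$ affine on each half of the time interval. The required midpoint value lies in $[0.8,2]$.

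Divide the curve into time steps $\Delta r_1^2$, with $r_1$ small depending only on $\delta$ and $\Lambda$. In the Galilean frame of one point, rescaled by $r_1$, the preceding point is $(-\Delta,O(r_1),O(r_1))$. The Harnack inequality thus applies at each step, and gives
$$f\ge c_\delta\omega\quad\text{on }Q_1\cap\{\xi\ge\delta\}.$$
Lemma 9 now gives $(c_\delta\omega-f)_+\le C\sqrt\delta\,c_\delta\omega+Cr$ on $Q_{1/2}^+$. Fix $\delta$ with $C\sqrt\delta\le1/2$. Scaling back,
$$\operatorname{osc}_{Q^+_{r/2}}q\le(1-c)\operatorname{osc}_{Q^+_{4r}}q+Cr .$$
Iteration gives power decay of the oscillation at wall points.

For two points at distance $h$, use this decay if they lie within $h^{1/10}$ of the wall, and the rescaled interior estimate otherwise. Thus $q\in C^\alpha_{\rm loc}$ up to the wall, for some $\alpha\in(0,1/3]$.

**Step 2: a paralinearization.** Let $\Delta_j$, $j\ge0$, be Littlewood–Paley projections in $(t,x)$ only, and put
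$$[f]_s=\sup_j2^{js}\|\Delta_jf\|_{L^2(\mathbb R^2\times\mathbb S)}.$$
Suppose $f\in L^\infty_\xi C^\alpha_{t,x}$ and $[f]_s<\infty$, with $s>0$. For smooth $\mathcal N$ with $\mathcal N(0)=0$ and a smooth cutoff $\chi$, we claim
$$\|\Delta_j(\chi\mathcal N(f))-\mathcal N'(f)\Delta_j(\chi f)\|_2\le C2^{-j(s+\alpha)}[f]_s .\tag{4.3}$$
Following Meyer [M], write
$$\mathcal N(f)=\sum_nm_n\Delta_nf,\qquad m_n=\int_0^1\mathcal N'\Big(\sum_{i<n}\Delta_if+\vartheta\Delta_nf\Big)d\vartheta.$$
The $m_n$ are uniformly $C^\alpha$ in $(t,x)$. For $M\ge1$,
$$\|m_n-\mathcal N'(f)\|_\infty\lesssim2^{-n\alpha},\qquad\|\nabla_{t,x}^M(\chi m_n)\|_\infty\lesssim2^{n(M-\alpha)}.$$

If $n<j-3$, only frequencies $\gtrsim2^j$ of $\chi m_n$ contribute to $\Delta_j(\chi m_n\Delta_nf)$. Its norm is therefore $\lesssim2^{-jM}2^{n(M-\alpha-s)}[f]_s$. Sum with $M>s+\alpha$.

If $n\ge j-3$, the commutator of $\Delta_j$ with $\chi m_n$ has $L^2$ operator norm $O(2^{-j\alpha})$. Also $\Delta_j\Delta_n=0$ unless $|n-j|\le1$.

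Together these give
$$\Delta_j(\chi\mathcal N(f))=\chi\mathcal N'(f)\Delta_jf+O_{L^2}\big(2^{-j(s+\alpha)}[f]_s\big).$$
Applying this also to $\mathcal N=\mathrm{id}$ proves (4.3).

**Step 3: tangential derivatives.** Fix a point $z_0$. Put $k=q(z_0)$, $g=q-k$ and $a_0=k^{-2}$. Write $-1/q=-1/k+a_0g+\mathcal N(g)$, so that $\mathcal N(0)=\mathcal N'(0)=0$. Modify $\mathcal N$ away from zero to make it smooth on $\mathbb R$. After even reflection, (4.1) and its boundary condition give, near $z_0$,
$$\mathcal Kg=\partial_\xi^2\big(a_0g+\mathcal N(g)\big)+\partial_\xi\big(\operatorname{sgn}(\xi)(v_0-Fq)\big).$$
By Step 1 there is a neighborhood $O$ of $z_0$ such that $C_0|\mathcal N'|\le1/2$ on $[-\sup_O|g|,\sup_O|g|]$. Here $C_0$ is the constant in (3.1).

Suppose $[\chi g]_s<\infty$ for all $\chi\in C_c^\infty(O)$. This is true for $s=\alpha$. Given $\chi$, put $f=\tilde\chi g$, where $0\le\tilde\chi\le1$ is a cutoff in $O$ equal to one on $\operatorname{supp}\chi$. Then
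$$(1+\mathcal K-a_0\partial_\xi^2)(\chi g)=\partial_\xi^2(\chi\mathcal N(f))+\partial_\xi g_1+g_0,$$
and $[g_0]_s+[g_1]_s<\infty$ by (4.3). From (3.1) and (4.3),
$$\|\Delta_j(\chi g)\|_2\le\tfrac12\|\Delta_j(\chi g)\|_2+C2^{-j(s+\alpha)}.$$
Thus $s$ can be replaced by $s+\alpha$, with the same $O$. By induction, all $(t,x)$-derivatives of $q$ and $1/q$ are in $L^2_{\rm loc}$ up to the wall.

**Step 4: normal derivatives.** Integrating (4.1) gives
$$(1/q)_\xi=v_0-Fq-\int_0^\xi(q_t+\xi'q_x)\,d\xi'.\tag{4.4}$$
So all tangential derivatives of $1/q$ lie in $L^2H^1_\xi$ locally. They are therefore continuous, and so are those of $q$. Induction in (4.4) gives all remaining derivatives. ∎

## 5. Arbitrary pressure

### The upper barrier and Theorem 2(i)

On $(0,2]$ we have $\Phi\ge s$, $\frac12\le\Phi'\le\Phi/s$ and $\Phi\Phi''\le-\frac12$. For $0<\varepsilon<1$ put
$$w^+=m\,\Phi(1-\eta+\varepsilon),\qquad m=C_2\big(1+(t+\varepsilon^4)^{-1/2}+(x+\varepsilon^4)^{-1/2}\big).$$
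If $C_2$ is large, depending only on $U,v_0,T$, then
$$\mathcal Pw^+\ge\Phi\cdot\big(\tfrac12m^3-CC_2^{-2}m^3-2Km\big)\ge0,$$
and the wall flux is at most $K/m-m/2\le v_0$.

On $t=0$ and $x=0$ we have $\sigma/w^+\le C\varepsilon^2$. Apply (1.5) to $1/w^+$ and an arbitrary solution, and let $\varepsilon\to0$. This proves (1.4).

Since $\int_0^1ds/\Phi(s)=\infty$, the function $Y=\int_0^\xi q\,d\xi'$ maps $[0,U)$ onto $[0,\infty)$. Its inverse $u$ is smooth, vanishes at $y=0$, and tends to $U$. Put $v=v_0-\int_0^yu_x\,dy'$. Differentiating $\int_0^\xi\xi'q\,d\xi'=\int_0^Yu\,dy$ in $x$ turns (4.4) into
$$(1/q)_\xi+Fq+Y_t+\xi Y_x-v=0.$$
Multiplying by $u_y=1/q$ gives the momentum equation. This proves Theorem 2(i). ∎

### Local existence

Let the data be nondegenerate and fix $T$. Choose an increasing convex $G\in C^2[0,1]$ with $G(0)=0$, $0<G\le1$ on $(0,1]$, and $\rho_iG(1-\eta)\le1$ for $t\le T$. Such a $G$ is obtained by integrating a positive nondecreasing minorant three times. Put $s=e^{-Kt}(1-\eta)$, so that $\mathcal Ts\le0$.

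*A lower barrier.* Let $g(\eta)$ be smooth and supported in $[0,\frac12]$, with $0\le g\le\frac12G(\frac14)$ and $g'(0)=-V$. For $K_1\ge K$ set
$$w^-=\tfrac12e^{-K_1t}H,\qquad H=G(s)+\varepsilon-g(\eta),\qquad t\le\tau:=\min\big(T,K_1^{-1}\log2\big).$$
Then $H\ge\frac12G(s)+\varepsilon$, and $s\ge\frac14$ on $\operatorname{supp}g$. For large $V$, the wall flux is at least
$$\tfrac14(V-G'(1))-8K/G(\tfrac14)\ge v_0.$$
Next choose $K_1$ so large that
$$\mathcal Pw^-\le\tfrac12e^{-K_1t}\big[(K-K_1)H+K|g'|+|g''|\big]\le0 .$$
The time $\tau$ depends only on $G$, $T$ and bounds for $U,v_0$.

*An approximate problem.* Take the data $\rho_i^\varepsilon=\max(\varepsilon,\min(\rho_i,1/\varepsilon))$, and impose $\rho=1/\varepsilon$ on $\eta=1$. These values lie between $1/w^+$ and $1/w^-$. Choose $W$ as in Section 2, equal to $1/\rho$ on an interval containing the ranges of $1/w^\pm$.

Given $\bar\rho\in L^1$, put $a=-W'(\bar\rho)$. Consider
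$$D\rho+(A\rho-a\rho_\eta)_\eta=0\qquad(0<t<\tau),$$
with these data and wall flux $v_0$. Write $\rho=1/\varepsilon+e^{K_2t}f$, with $f$ in
$$\mathcal H=\{f:\ f,f_\eta\in L^2,\ f|_{\eta=1}=0\}.$$
The associated bilinear form is
$$E(f,\varphi)=\int\big[-f(\varphi_t+\eta U\varphi_x)+K_2f\varphi+(af_\eta-Af)\varphi_\eta\big].$$
For large $K_2$ and smooth $\varphi\in\mathcal H$ vanishing near $t=\tau$ and $x=L$,
$$E(\varphi,\varphi)\ge c\Big(\|\varphi\|_{\mathcal H}^2+\int_{t=0}\varphi^2+\int_{x=0}\eta U\varphi^2\Big).$$
Lions' theorem [L] states that, under such a coercivity bound, every functional bounded in the norm on the right equals $E(f,\cdot)$ for some $f\in\mathcal H$, with the corresponding norm bound. This gives a weak solution, bounded in $\mathcal H$ independently of $\bar\rho$.

To obtain traces, mollify $f$ with a kernel that samples only later $t$ and larger $x$. Away from $t=\tau$ and $x=L$, the mollifications satisfy $f_n\to f$ in $\mathcal H$ and $Df_n\to Df$ in $\mathcal H^*$. Let $\chi(t,x)$ be a cutoff vanishing near those two faces. Integrate $D(\chi^2(f_n-f_m)^2)$ over $\{t>t_1,\ x>x_1\}$. The two boundary terms have the same sign. Hence $\chi f\in C_tL^2$ and $\sqrt\eta\,\chi f\in C_xL^2$. The weak formulation identifies the traces with the data, and the energy inequality gives uniqueness.

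By (3.2), applied with cutoffs in the variable $\xi$, the image of $\bar\rho\mapsto\rho$ is bounded in $H^{1/3}$ on interior compact sets. It is also bounded in $L^2$, hence precompact in $L^1$. Uniqueness for the linear problem makes the map continuous on $L^1$. Schauder's theorem gives a fixed point $\rho^\varepsilon$.

Lemma 5 with $\varphi=1$ gives $1/w^+\le\rho^\varepsilon\le1/w^-$. Hence $W(\rho^\varepsilon)=1/\rho^\varepsilon$. Lemma 6 now yields a regular solution on $(0,\tau)$ as $\varepsilon\to0$.

### Proof of Theorem 3

(i) Local existence and uniqueness define $T_*$. Suppose $T_*<\infty$ and $w|_{\eta=0}\ge c$ for $t<T_*$, where $0<c\le1$. Choose $G$ for $T=T_*+1$.

The function $w^-=ce^{-Kt}G(s)$ satisfies $\mathcal Pw^-\le0$ and (1.3). It lies below $1/\rho_i$ on $t=0$ and $x=0$, and below $w$ on the wall. By Section 2, $w\ge w^-$.

We can therefore restart at any $t_0<T_*$ with a lifespan independent of $t_0$. By uniqueness the solutions agree on their overlap. This contradicts maximality. Since the wall shear is bounded below on each shorter time interval, (i) follows.

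(ii) Put $U_-=\inf U$ and $K_3=2\sup|U_x|/U_-$, and fix $0<\delta\le U_-e^{-K_3L}/4$. Let $Z$ be smooth and nondecreasing, equal to zero on $(-\infty,1]$ and to one on $[2,\infty)$. For a small constant $m>0$, define
$$\omega=Uw^-=m\,e^{-x}Z(\zeta),\qquad\zeta=e^{-K_3x}(U-\xi)/\delta .$$
We have $U\mathcal Pw^-=\mathcal T\omega-\omega^2\omega_{\xi\xi}$. Where $\zeta>2$, this equals $-\xi\omega\le0$. Where $1\le\zeta\le2$, we have $\xi\ge U_-/2$ and $\mathcal T\zeta=-(U_x+K_3\xi)\zeta\le0$. There
$$U\mathcal Pw^-\le\omega\,(-U_-/2+Cm^2\delta^{-2})\le0$$
for small $m$. Decrease $m$ so that $w^-\le1/\rho_i$ on $t=0$ and $x=0$, and put $\kappa=me^{-L}$.

On the wall $\omega\ge\kappa$. The wall flux is $-P_x/\omega$, which is at least $v_0$ by hypothesis. For $T<T_*$, the function $\rho$ is bounded on the support of $w^-$. So $(\rho-1/w^-)_+$ vanishes near $\{w^-=0\}$, and Lemma 5 applies with $\varphi=1$ on that support.

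It gives $w\ge w^-$. Thus $u_y(t,x,0)\ge\kappa$, and $T_*=\infty$ by (i). ∎

## 6. Favorable pressure

The next estimate handles both blowing and degenerate data.

**Proposition 11.** Let $P_x\le0$, and let $\rho$ be a regular solution on $(0,T')$, $T'\le T$, with admissible data. Then $\rho\le C$ for $\eta\le\theta_0$, for some $\theta_0>0$. For each $\theta<1$, also $\rho\le Cd^{-N}$ for $\eta\le\theta$. The constants depend only on $T,L,U,v_0,\theta$ and the constants in (a) and (b).

*Proof.* **Step 1: an $L^9$ bound near the wall.** Let $\psi=\psi_0(e^{Kt}\eta/\eta_*)$, where $\psi_0$ is smooth and nonincreasing, equal to one on $[0,\frac12]$ and to zero on $[1,\infty)$. Since $A|_{\eta=0}\ge0$, we have $A\ge-K\eta$, so $\mathcal T\psi\le0$. Equation (1.2) gives
$$D(\rho^9)+(A\rho^9-9\rho^6\rho_\eta)_\eta=8B\rho^9-72\rho^5\rho_\eta^2 .$$
On the wall, the flux in this identity is $9v_0\rho^8-8A\rho^9\le C\rho^8$. Moreover,
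$$\rho^8|_{\eta=0}\le C\int_0^1\big(\rho^7|\rho_\eta|\psi^9+(\rho\psi)^8\big)\,d\eta,$$
and, for every $\epsilon>0$,
$$\rho^7|\rho_\eta|\psi^9+\rho^6|\rho_\eta|\psi^8\le\epsilon\,\rho^5\rho_\eta^2\psi^9+C_\epsilon\big((\rho\psi)^9+(\rho\psi)^7\big).$$
Multiply the identity by $\psi^9$ and integrate. The outflow term has the favorable sign. The data terms are justified because $\rho$ is regular, and they are bounded by (a). Gronwall's inequality gives
$$\sup_t\int(\rho\psi)^9\,dx\,d\eta\le C.\tag{6.1}$$

**Step 2: a pointwise bound near the wall.** Choose $\xi_*>0$ such that $\psi=1$ for $\xi\le\xi_*$. Let
$$S=\sup_{\xi<\xi_*}(\xi_*-\xi)\,q<\infty.$$
Pick $z_0=(t_0,x_0,\xi_0)$ where this quantity is at least $S/2$, and put $R=q(z_0)$. Suppose $S$ is large. Then $R$ is large and $R^{-2}\ll\xi_*-\xi_0$.

Use (4.2) with $\tau=\ell=R^{-2}$. If $\xi_0<\ell$, work in $Q_2^+$ based at $(t_0,x_0,0)$. Otherwise work in $Q_1$ in the Galilean frame of $z_0$.

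By the choice of $z_0$, the rescaled function $\hat q$ is at most $4$. The force is bounded and nonnegative, and the wall datum is $O(1/R)$. By (a), $e=(\hat q-\frac12)_+$ takes zero data. The Jacobian of the scaling is $\tau^2\ell^2=R^{-8}$. Lemma 9 and (6.1) give
$$\tfrac12\le C\Big(\int\hat q^{\,9}\Big)^{1/2}+\frac CR\le CR^{-1/2}.$$
Hence $R$, and therefore $S$, is bounded. This is the first assertion.

**Step 3: the mass above a large level.** Fix $\theta'\in(\theta,1)$. We show that there is $\gamma'>0$ with the following property. For large $R$, every $t_0<T'$, and every disc $\mathcal B$ in the $(x,\eta)$ plane of radius $\frac12R^{-1+\gamma'}$ centered in $[0,L]\times[0,\theta']$,
$$\int_{\mathcal B}(\rho(t_0)-R)_+\,dx\,d\eta\le CR^{-1-\gamma'}.\tag{6.2}$$
The argument is a transported version of the local mass estimate of Herrero and Pierre [HP].

Extend the field $(\eta U,A)$ to the plane by evaluating it at the nearest point of $[0,L]\times[0,1]$. Let $K'$ be its Lipschitz constant. Let $(X(t),H(t))$ be its trajectory through the center of $\mathcal B$ at time $t_0$. Then $X'\ge0$ and $1-H\ge e^{-KT}(1-\theta')$. For $t\le t_0$ put
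$$\varphi=\Big(1-r^{-2}e^{2K'(t-t_0)}\big|(x,\eta)-(X,H)\big|^2\Big)_+^3 .$$
Then $\mathcal T\varphi\le0$ and $|\varphi_{\eta\eta}|\le Cr^{-2}\varphi^{1/3}$. The support lies within $Cr$ of the trajectory. For small $r$ it is therefore contained in $\{\eta\le\theta''\}$, with $\theta''<1$ fixed. Let $\gamma$ be the exponent in (b) for $\theta''$.

Apply (2.1) with the supersolution $\tilde\rho=Re^{K(t-t_0)}$. By Step 2, the wall terms vanish for large $R$. By (b), the initial term is at most $Cr^{1+\gamma}$.

By (a), the inflow integrand can be nonzero only at times when $|X|\le Cr$ and $H\ge\eta_*/2$. At these times $X'\ge c$. Since $X$ is monotone, they form a set of measure $O(r)$. The inflow term is thus also at most $Cr^{1+\gamma}$.

Finally, $\Gamma\le C\min(R^{-1},R^{-2}z_+)\le CR^{-4/3}z_+^{1/3}$. Young's inequality gives
$$\Gamma|\varphi_{\eta\eta}|\le z_+\varphi+Cr^{-3}R^{-2}1_{\varphi>0}.$$
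By Gronwall's inequality,
$$\int_{t=t_0}z_+\varphi\le C\big(r^{1+\gamma}+r^{-1}R^{-2}\big).$$
Choosing $r=R^{-2/(2+\gamma)}$ proves (6.2), with $\gamma'=\gamma/(2+\gamma)$.

**Step 4: a pointwise bound away from the wall.** Put $N=2/\gamma'$ and $d_1=\min(d,\eta,\theta'-\eta)$. Let
$$S=\sup_{0<\eta<\theta'}d_1^N\,q<\infty.$$
Pick $z_0$ where this quantity is at least $S/2$. Set $R=q(z_0)$, $d_0=d_1(z_0)$, $\tau=cd_0$ and $\ell=\sqrt\tau/R$, with $c$ small. If $S$ is large, then $R$ is large and $\ell\le\tau$.

Rescale by (4.2) in the frame given by
$$X''=F(t,X),\qquad X(t_0)=x_0,\qquad X'(t_0)=\xi_0.$$
On the cylinder corresponding to $Q_1$ we have $d_1\ge d_0/2$, so $\hat q\le2^{N+1}$. This cylinder can leave the domain only through $x=L$. The rescaled force is
$$\frac\tau\ell\big(F(t,x)-F(t,X(t))\big)=O(\tau^2).$$

Each time slice of the cylinder has diameter $O(1/R)$. By (6.2) at the level $\frac12R\min U$, the integral of $(q-R/2)_+$ over each slice is at most $CR^{-1-\gamma'}$. Lemma 9 gives
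$$\tfrac14\le C\int_{Q_1}\big(\hat q-\tfrac12\big)_+\le C\,\frac{\tau R^{-1-\gamma'}}{R\,\tau^2\ell^2}=CR^{-\gamma'}\tau^{-2}.$$
Thus $d_0^NR\le C$, so $S\le C$. Together with Step 2, this proves the proposition. ∎

**Proof of Theorem 1.** The data $\min(\rho_i,n)$ are nondegenerate and satisfy (a) and (b) uniformly in $n$. By Proposition 11, the wall shear of the corresponding solutions stays bounded below on bounded time intervals. By Theorem 3(i), these solutions are global.

Proposition 11 and (1.4) verify the hypotheses of Lemma 6. The limit is a solution with the stated lower bounds. Theorem 2 gives uniqueness and smoothness.

It remains to check the physical data. Since $\rho$ takes its data and is bounded near the wall, the heights $\int_0^\eta\rho\,d\eta'$ take theirs in the averaged $L^1$ sense on $\{\eta<\theta\}$. The area between two monotone graphs equals the area between their inverses. Hence $u$ takes $u_0$ and $u_1$ in the averaged $L^1_{\rm loc}$ sense. ∎

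## 7. Long-time behavior

**Proof of Corollary 4.** Here $\lambda_0=0$ and $\sigma=U(1-\eta)$. Test (1.2) with $\varphi_\delta$, using $\mathcal T\varphi_\delta\le0$ and $\partial_\eta^2\varphi_\delta\ge0$. For every $s>0$ we obtain, integrating over $t\le s$,
$$\int_{t=s}\sigma\rho\le\int_{t=0}\sigma\rho_0+\int_{x=0}\eta U\sigma\rho_1+\int_{\eta=0}U(w+|v_0|).$$
The right side is finite by the hypotheses and (1.4). Apply (1.5), in both orders, to $\rho$ and $\rho(\cdot+T_0)$:
$$\sup_x\int_0^\infty\!\!\int_0^1\eta U\sigma\,|\rho(t+T_0)-\rho(t)|\,d\eta\,dt<\infty .$$
Hence $\rho(\cdot+nT_0)$ is Cauchy in $L^\infty_xL^1(\eta\sigma\,d\eta\,dt)$ over one period. Its limit is periodic and takes the inflow data. The same inequality for two different initial data shows that the limit does not depend on $\rho_0$.

Estimate (1.4), applied from the times $nT_0$, bounds $w$ above, locally and uniformly in $n$. Since $P_x\le0$ and $v_0\le0$, the barrier in the proof of Theorem 3(ii) works for every small $\delta$. It bounds $w$ below on each $\{\eta\le\theta\}$, uniformly in time. Proposition 10 then gives convergence in $C^\infty_{\rm loc}$.

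In the steady case, the last display holds with any $s>0$ in place of $T_0$. The limit therefore has every period, so it is steady. ∎

**Example: the impulsively started plate.** Take $U\equiv1$, $v_0=0$ and $\rho_0=\rho_1=0$, that is, $u_0=u_1=1$ for $y>0$. This is Stewartson's problem [S]. Theorem 1 gives a unique solution, smooth for $t,x>0$.

Multiply $\varphi_\delta$ in (2.1) by a nondecreasing function of $x-t$ that vanishes for $x\le t$. Since $\mathcal T(x-t)\le0$, comparison shows that $u$ equals Rayleigh's solution $\operatorname{erf}\big(y/(2\sqrt t)\big)$ for $x>t$.

The Blasius flow is a steady solution with $\rho_1=0$. By Corollary 4, $u$ converges to it as $t\to\infty$. Rayleigh's solution tends to zero instead, so $u$ is not real-analytic in $t$. The smoothness in Theorem 1 therefore cannot be improved to analyticity, even for constant $U$ and $v_0$.

## References

[B] F. Bouchut, *Hypoelliptic regularity in kinetic equations*, J. Math. Pures Appl. 81 (2002).

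[GIMV] F. Golse, C. Imbert, C. Mouhot, A. Vasseur, *Harnack inequality for kinetic Fokker–Planck equations with rough coefficients and application to the Landau equation*, Ann. Sc. Norm. Super. Pisa 19 (2019); arXiv:1607.08068.

[GWZ] Y. Guo, Y. Wang, Z. Zhang, *Dynamic stability for steady Prandtl solutions*, arXiv:2208.00569.

[HP] M. A. Herrero, M. Pierre, *The Cauchy problem for $u_t=\Delta u^m$ when $0<m<1$*, Trans. Amer. Math. Soc. 291 (1985).

[JLY] H. Jia, Z. Lei, C. Yuan, *Global well-posedness and regularity of the dynamical Prandtl equation*, arXiv:2606.13134.

[L] J.-L. Lions, *Équations différentielles opérationnelles et problèmes aux limites*, Springer, 1961.

[M] Y. Meyer, *Remarques sur un théorème de J.-M. Bony*, Rend. Circ. Mat. Palermo, Suppl. 1 (1981).

[OS] O. A. Oleinik, V. N. Samokhin, *Mathematical Models in Boundary Layer Theory*, Chapman & Hall/CRC, 1999.

[PP] A. Pascucci, S. Polidoro, *The Moser's iterative method for a class of ultraparabolic equations*, Commun. Contemp. Math. 6 (2004).

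[S] K. Stewartson, *On the impulsive motion of a flat plate in a viscous fluid*, Quart. J. Mech. Appl. Math. 4 (1951).

[WZ] Y.-G. Wang, S.-Y. Zhu, *Separation of the two-dimensional unsteady Prandtl boundary layers under an adverse pressure gradient*, arXiv:1801.10481.

[XZ] Z. Xin, L. Zhang, *On the global existence of solutions to the Prandtl's system*, Adv. Math. 181 (2004).

[XZZ] Z. Xin, L. Zhang, J. Zhao, *Global well-posedness and regularity of weak solutions to the Prandtl's system*, arXiv:2203.08988.

[Z] Y. Zhu, *Velocity averaging and Hölder regularity for kinetic Fokker–Planck equations with general transport operators and rough coefficients*, arXiv:2010.03867.

[ZW] S.-Y. Zhu, Y.-G. Wang, *Well-posedness of the two-dimensional unsteady Prandtl system in Sobolev space with degenerate critical points*, arXiv:2609.10936.
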